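\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\cur}{\mathsf{j}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\ex}[1]{\left\langle #1\right\rangle}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{\bf Fluctuations of Entropy Production\\ for Interacting Quantum Spin Chains}
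\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spin chain placed between two different reservoirs relaxes to a non equilibrium invariant state of a quantum Markov semigroup. We determine the large deviations of the current and of the entropy production in this state for long chains. The Hamiltonian is any translation invariant, finite range, number conserving interaction with non vanishing hopping. The spins undergo dephasing at any fixed positive rate. We prove that the rescaled cumulant generating function converges, on the whole real line, to the expression predicted by macroscopic fluctuation theory, with mobility given by the quantum Green--Kubo formula. We also prove the additivity principle of Bodineau and Derrida on an explicit interval of currents, and for all currents when the driving is strong.
\end{abstract}

\section{Introduction}

Entropy production measures how far an invariant state of a quantum Markov semigroup (QMS) lies from equilibrium. Fagnola and Rebolledo \cite{FR} defined it by comparing a forward and a backward evolution. They proposed it as a tool for finding non equilibrium states that are rich and can still be analysed in detail. In classical physics the best understood states of this kind belong to diffusive systems driven at the boundary. Macroscopic fluctuation theory \cite{BDGJL06,BDGJL15,BD} predicts the whole statistics of their entropy production from two functions, the diffusivity $D$ and the mobility $\sigma$.

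In this paper we prove this prediction for interacting quantum spin chains with dephasing. We work with the entropy delivered to the reservoirs \cite{SL}. This is a random variable, and its mean rate need not coincide with the index of \cite{FR}. Its cumulant generating function is given by the principal eigenvalue $\theta_N(s)$ of a deformed generator \cite{DDM,JPW}, where $N$ is the length of the chain. We show (Theorem \ref{th:main}) that, for every real $s$,
\[
\lim_{N\to\infty}N\theta_N(s)=\sup\ \frac1T\int_0^T\!\!\int_0^1
\Big(sj-\frac{(j+D(u)\partial_xu)^2}{4\sigma(u)}\Big)dx\,dt .
\]
The supremum runs over time periodic densities $u$ and currents $j$ that obey the continuity equation and the boundary conditions. Theorem \ref{th:add} solves this variational problem in a range of currents. No small parameter and no integrability is involved.

For the chain without interaction, the invariant state and its current fluctuations were studied in \cite{Z10b,Z14,CGLP}; see \cite{IFS} for an exact result on the infinite line. With interaction, diffusion was observed numerically in \cite{Z10a}, and bounds on diffusion coefficients of open chains appear in \cite{AD,ZN}. The relation between macroscopic fluctuation theory and noisy quantum systems is discussed in \cite{Bernard}. For classical systems, hydrodynamic large deviations go back to \cite{KOV} and, in the non gradient case, to \cite{Quastel}. The exchange of the limits $t\to\infty$ and $N\to\infty$ was justified for a gradient exclusion process in \cite{BGL}. To our knowledge, no derivation of the formula above was known for an interacting quantum Hamiltonian at a fixed noise rate.

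There are two obstacles. First, dephasing does not move particles, so the spectral gap and the sector condition of Varadhan's non gradient method \cite{Varadhan,KL} are missing; see \cite{Olla} for this limitation. We obtain his decomposition of the current by a commutator argument in the spirit of hypocoercivity \cite{DMS}. Second, the classical lower bound rests on a change of path measure and on Jensen's inequality, which do not apply to time ordered products of operators. We replace them by an estimate on the \emph{inverse} of the Perron eigenvector. On the macroscopic side we borrow the Hamilton--Jacobi point of view from \cite{FK} and closed measures from \cite{Mane}.

The paper is organised as follows. Section \ref{s:model} introduces the semigroups and their entropy production. Section \ref{s:fd} decomposes the current for the forward and the backward dynamics. The fluctuation formula is stated, and evaluated, in Section \ref{s:formula}. Section \ref{s:micro} contains the estimates on the eigenvalue and Section \ref{s:proof} completes the proof. Two examples and some open questions follow.

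\section{Entropy production for a spin chain}\label{s:model}

Each site $x\in\mathbb Z$ carries a space $\mathbb C^2$ with lowering operator $a_x$. Put $n_x=a_x^*a_x$ and $Z_x=1-2n_x$, and let $\tau$ be the shift $x\mapsto x+1$. Configurations $\eta=(\eta_x)$, with $\eta_x\in\{0,1\}$, label the joint eigenvectors $|\eta\rangle$ of the $n_x$. For a bond $b=\{x,x+1\}$, we write $\eta^b$ for $\eta$ with $\eta_x$ and $\eta_{x+1}$ exchanged.

For an interval $\Lambda$ let $H_\Lambda=\sum_{I\subseteq\Lambda}h_I$, the sum being over intervals $I$. We assume the following throughout.

\smallskip
\noindent({\bf H1}) {\it The operator $h_I$ is self-adjoint, acts on $I$ and commutes with $\sum_{x\in I}n_x$. Moreover $h_{I+1}=\tau h_I$, and $h_I=0$ if ${\rm diam}\,I>R$.}

\noindent({\bf H2}) {\it $\langle\eta|H_\Lambda|\eta^b\rangle\ne0$ whenever $b\subseteq\Lambda$ and $\eta^b\neq\eta$.}
\smallskip

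These matrix elements take finitely many values, so they are bounded away from zero. Fix $\gamma,\gamma_0>0$ and densities $0<u_R\le u_L<1$. Put
\[
\chi(u)=u(1-u),\qquad \mu_{L,R}=\log\frac{u_{L,R}}{1-u_{L,R}},\qquad \Delta=\mu_L-\mu_R .
\]
On the sites $0,\dots,N$ we consider the QMS with generator
\begin{equation}\label{eq:gen}
\Ll_N(g)=K^*g+\sum_\ell L_\ell^*gL_\ell+gK,\qquad
K=-\mi H_{[0,N]}-\tfrac12\sum_\ell L_\ell^*L_\ell .
\end{equation}
The $L_\ell$ are the dephasing operators $\sqrt{\gamma/2}\,Z_x$, $0\le x\le N$, and the reservoir operators
\[
\sqrt{\gamma_0u_L}\,a_0^*,\quad \sqrt{\gamma_0(1-u_L)}\,a_0,\quad
\sqrt{\gamma_0u_R}\,a_N^*,\quad \sqrt{\gamma_0(1-u_R)}\,a_N .
\]

Let $\Ll_{N,s}$ be obtained by multiplying the first two reservoir operators by $e^{s/2}$ and $e^{-s/2}$, leaving $K$ unchanged. If $\mathcal N_t$ is the net number of particles injected by the left reservoir up to time $t$, starting from a state $\rho$, then $\mathbb E\,e^{s\mathcal N_t}=\tr\rho\,e^{t\Ll_{N,s}}(1)$; see \cite{DDM,JPW}. Up to a term bounded in $t$, the entropy delivered to the reservoirs is $\Delta\cdot\mathcal N_t$.

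\begin{proposition}\label{p:perron}
For real $s$, the largest real part $\theta_N(s)$ of the spectrum of $\Ll_{N,s}$ is an eigenvalue with a positive definite eigenvector $\Psi$. It is convex and analytic in $s$, and equals $\lim_{t\to\infty} t^{-1}\log\mathbb E\,e^{s\mathcal N_t}$ for every initial state.
\end{proposition}

\pf The span of the $L_\ell$ is self-adjoint. Hence the projection on a subspace invariant under $K$ and all $L_\ell$ commutes with all $Z_x$, with $H_{[0,N]}$ and with $a_0$. It is therefore a function of $\eta$, invariant under exchanges by ({\bf H2}), and independent of $\eta_0$. So it is trivial, and the positive semigroup $e^{t\Ll_{N,s}}$ is irreducible. The Perron--Frobenius theorem \cite{EHK,JPW} gives a simple eigenvalue with $\Psi>0$, and the other claims follow.\qed

By the G\"artner--Ellis theorem, $\mathcal N_t/t$ satisfies a large deviation principle with rate function $U_N(q)=\sup_s(sq-\theta_N(s))$.

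\begin{definition}
The \emph{cumulant generating function of entropy production} is $\alpha\mapsto\theta_N(\alpha\Delta)$. The \emph{mean entropy production rate} is $\mathbf{ep}_N=\Delta\,\theta_N'(0)$.
\end{definition}

We use the commuting contractive projections $Q_xg=(g-Z_xgZ_x)/2$. An operator $g$ is \emph{odd at $x$} if $Q_xg=g$, and \emph{diagonal} if $Q_xg=0$ for all $x$. Each $Q_x$ commutes with multiplication by diagonal operators. If $\prod_{x\in I}(1-Q_x)g=0$, then $g$ is a sum of $|I|$ operators, each odd at a site of $I$ and of norm at most $\|g\|$; they are self-adjoint if $g$ is. This applies to $g=\mi[h_I,W]$ for every diagonal $W$.

\section{Forward and backward decompositions of the current}\label{s:fd}

In this section the chain is infinite. Let $\fA$ be the algebra of local operators commuting with the particle number. Write $\fA=\fD\oplus\fO$, where $\fD$ consists of diagonal operators and $\fO$ of operators with zero diagonal. Put $\nabla=\tau-1$ and
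\[
\Aa=\sum_I\mi[h_I,\cdot\,],\quad \Ss=-\gamma\sum_xQ_x,\quad \Ll=\Aa+\Ss,\quad
\cur=\sum_{\min I=0}\mi\Big[h_I,\sum_x xn_x\Big]\in\fO .
\]
The operator $\cur$ is the particle current. The diagonal product state $\omega_u$ of density $u$ is a trace on $\fA$. Let $|g|_u^2=\omega_u(g^*g)$ and
\[
\ip fg=\sum_x\big(\omega_u(f^*\tau^xg)-\omega_u(f^*)\omega_u(g)\big),\qquad \|g\|_u^2=\ip gg .
\]
Constants and gradients are null for $\|\cdot\|_u$. For $g\in\fO$, the polynomial $u\mapsto\|g\|_u^2$ vanishes at $0$ and $1$, so it is at most $C_g\chi(u)$.

Let $0<u<1$. A \emph{monomial} is a product, over distinct sites, of factors $\zeta_x=\chi^{-1/2}(n_x-u)$, $\chi^{-1/4}a_x$ and $\chi^{-1/4}a_x^*$, with as many $a$ as $a^*$. Monomials form an orthonormal basis for $|\cdot|_u$. The non constant ones, modulo translations, form an orthonormal basis of the Hilbert space $\mathsf h_u$ defined by $\ip\cdot\cdot$. On this space $\Aa$ is antisymmetric, and it maps $\fD$ into $\fO$. The map $-\Ss/\gamma$ multiplies a monomial by its number of odd sites, which is $0$ or at least $2$.

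Suppose that each monomial of $g$ has at most $k$ odd sites, at least one of them in a given set $\Lambda$. Then at most $k|\Lambda|$ translates of a monomial occur in $g$, so
\begin{equation}\label{eq:pin}
\|g\|_u^2\le k|\Lambda|\,|g|_u^2 .
\end{equation}

Let $\fA_0=\{g\in\fA:\omega_u(g)=0\text{ for all }u\}$. It contains $\fO$, $\Ll\fA$ and $\nabla\fA$. On $\fD$ define the orthogonal projections $p_b\psi(\eta)=(\psi(\eta)-\psi(\eta^b))/2$. A combination of the products $\zeta_A=\prod_{x\in A}\zeta_x$ lies in $\fA_0$ exactly when its coefficients add up to zero for each value of $|A|$. Hence $\fD\cap\fA_0$ is spanned by the ranges of the $p_b$.

Put $t_b(\eta)=\sum_{I\supseteq b}\langle\eta|h_I|\eta^b\rangle$. Define $k_b\in\fO$ by $k_b|\eta\rangle=(2\mi t_b(\eta))^{-1}|\eta^b\rangle$ if $\eta^b\ne\eta$, and $k_b|\eta\rangle=0$ otherwise.

\begin{lemma}\label{l:hop}
Let $\psi\in\fD$ and $p_b\psi=\psi$. Then $\Aa(k_b\psi)=\psi+r(\psi)$, where $r(\psi)$ is a sum of operators each odd at a site within distance $2R$ of $b$. If $\psi$ is self-adjoint, so is $k_b\psi$. Uniformly in $u$,
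\[
\|r(\psi)\|_u^2+\|k_b\psi\|_u^2\le C\sum_{b'}|p_{b'}\psi|_u^2 .
\]
\end{lemma}

\pf The diagonal element of $\Aa(k_b\psi)$ at $\eta$ is $\psi(\eta)/2-\psi(\eta^b)/2=\psi(\eta)$. Self-adjointness follows from $t_b(\eta^b)=\overline{t_b(\eta)}$.

The finitely many $I$ that meet the support of $k_b$ contribute at most $C|\psi|_u$ to $|r(\psi)|_u$, with odd sites in $I\cup b$. Any other $I$ contributes $k_b\,\mi[h_I,\psi]$. The odd sites of its monomials are those of $b$ and a non empty subset of $I$. Therefore these terms are orthogonal for disjoint intervals. The average of $\psi$ over permutations of $I$ commutes with $h_I$, and adjacent exchanges generate these permutations. Thus $|[h_I,\psi]|_u\le C\sum_{b'\subseteq I}|p_{b'}\psi|_u$. Sum the squares and apply (\ref{eq:pin}).\qed

In particular $\psi=\Ll(k_b\psi)+2\gamma k_b\psi-r(\psi)$, so that $\fA_0=\Ll\fA+\fO$. The algebraic part of Lemma \ref{l:hop} also holds on the finite chain, with $H_{[0,N]}$ in the definition of $t_b$.

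Let $v$ be a formal series in the basis of $\mathsf h_u$. Denote by $v^o$ its off-diagonal part, and by $v_l$ the finite sum of its terms of diameter at most $l$.

\begin{lemma}\label{l:flux}
Let $z\in\mathsf h_u$ and suppose that $\ip v{\Ll g}=\ip zg$ for all $g\in\fA$. Then
\[
2\gamma\|v^o_l\|_u^2+\re\ip z{v_l}\le C_u\,\|v^o_{l+R}-v^o_{l-R}\|_u\,\|v_{l+R}-v_{l-R}\|_u .
\]
\end{lemma}

\pf Take $g=v_l$. The left side is then at most $|\ip{v-v_l}{\Aa v_l}|$. Only the intervals near the two ends of a monomial can change its diameter, and they change it by at most $R$. So the matrix elements of $\Aa$ between different diameters have bounded column sums and, by antisymmetry, bounded row sums. They vanish between two diagonal monomials. Schur's test gives the claim.\qed

\begin{proposition}\label{p:liouville}
Let $0<u<1$. Let $\nu$ be a linear functional on $\fA_0$ that vanishes on $\Ll\fA+\nabla\fA_0+\mathbb C\nabla n_0$ and is bounded on $(\fO,\|\cdot\|_u)$. Then $\nu=0$.
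\end{proposition}

\pf Let $\Lambda$ be an interval of $4l$ sites, and let $P=\sum_{b\subseteq\Lambda}p_b$ act on diagonal operators supported in $\Lambda$. Up to a factor, $-P$ generates the symmetric exclusion process. Its gap is at least $cl^{-2}$ for every particle number \cite{CLR}. Hence a diagonal $g\in\fA_0$ supported in $\Lambda$ can be written $g=P\varphi$ with $\sum_{b\subseteq\Lambda}|p_b\varphi|_u^2\le Cl^2|g|_u^2$. Projections of disjoint bonds commute, and only two bonds cross the boundary of $\Lambda$. Expanding $|P\varphi|_u^2$ we find
\[
\sum_{b\subseteq\Lambda}\sum_{b'}|p_{b'}p_b\varphi|_u^2\le|g|_u^2+C\sum_{b\subseteq\Lambda}|p_b\varphi|_u^2\le Cl^2|g|_u^2 .
\]
Lemma \ref{l:hop} now gives $|\nu(g)|^2\le4l\sum_{b\subseteq\Lambda}|\nu(p_b\varphi)|^2\le Cl^3|g|_u^2$.

Extend $\nu$ to $\fA$ with $\nu(1)=0$. One constant is free for each value of $|A|$. Choose it so that the $\nu(\zeta_A)$, $A\subseteq\Lambda$, have mean zero for each cardinality. The last estimate then reads
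\begin{equation}\label{eq:poinc}
\sum_{A\subseteq\Lambda}|\nu(\zeta_A)|^2\le Cl^3 .
\end{equation}
The number $c_k=\nu(\nabla\zeta_A)$ depends only on $k=|A|$, and $c_1=0$. Comparing $A$ with $A+2l$ in (\ref{eq:poinc}) gives $\binom{2l}kl^2|c_k|^2\le Cl^3$ for all $l$. So all $c_k$ vanish and the extension is translation invariant.

Thus $\nu=\ip v\cdot$ for a formal series $v$, whose part $v^o\in\mathsf h_u$ does not depend on $l$. A set of diameter at most $3l$ has at least $l$ translates in $\Lambda$, so $\|v_{3l}\|_u\le Cl$. Apply Lemma \ref{l:flux} with $z=0$ at the diameters $l,\dots,2l-1$ and average. By the Schwarz inequality, $\|v_l^o\|_u^2\le C\|v^o-v^o_{l-R}\|_u$, which tends to $0$. Hence $\nu$ vanishes on $\fO$, and so on $\fA_0=\Ll\fA+\fO$.\qed

The next statement is the dual form of Proposition \ref{p:liouville}, made uniform in the density. It is proved in the Appendix.

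\begin{proposition}\label{p:patch}
For every $\varepsilon>0$ there is $r\in\fO$ with $\sup_u\|r\|_u\le\varepsilon$ and $\cur-r\in\Ll\fA+\nabla\fA$.
\end{proposition}

For $f\in\fA$ put $f^\circ=\sum_xQ_0\tau^xf$. This is a finite sum, and $\gamma|f^\circ|_u^2=-\ip f{\Ss f}$.

\begin{theorem}\label{th:fd}
For $0<u<1$, the closure of $\Ll$ generates a contraction semigroup on $\mathsf h_u$, and the Green--Kubo limit
\begin{equation}\label{eq:gk}
\sigma(u)=\lim_{\lambda\to0^+}\int_0^\infty e^{-\lambda t}\ip\cur{e^{t\Ll}\cur}\,dt
\end{equation}
exists. The function $D=\sigma/\chi$ is continuous on $(0,1)$ and lies between two positive constants. Put $\Phi(u)=\int_0^uD$ and $\sigma(0)=\sigma(1)=0$. For every $\varepsilon>0$ there are self-adjoint $f_i,\Phi_i,r_i\in\fA$, with $r_i$ odd at $0$, such that
\begin{equation}\label{eq:fd}
\cur+(\Aa+\Ss)f_1=-\nabla\Phi_1+r_1,\qquad \cur+(\Aa-\Ss)f_2=\nabla\Phi_2+r_2,
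\end{equation}
and, for $i=1,2$ and all $u\in[0,1]$,
\[
|r_i|_u\le\varepsilon,\qquad|\omega_u(\Phi_i)-\Phi(u)|\le\varepsilon,\qquad\big|\gamma|f_i^\circ|_u^2-\sigma(u)\big|\le\varepsilon .
\]
\end{theorem}

\pf If $v\in\mathsf h_u$, Lemma \ref{l:flux} gives $2\gamma\|v^o\|_u^2+\re\ip zv\le0$. With $z=\lambda v$, this shows that $\lambda-\Ll$ has dense range for $\lambda>0$. Since $\Ll$ is dissipative, the Lumer--Phillips theorem applies. For $v^\lambda=(\lambda-\Ll^*)^{-1}\cur$ the same inequality reads
\begin{equation}\label{eq:energy}
\lambda\|v^\lambda\|_u^2+2\gamma\|(v^\lambda)^o\|_u^2\le\re\ip{v^\lambda}\cur .
\end{equation}
Therefore $\|(v^\lambda)^o\|_u\le C\chi^{1/2}$, and $\lambda v^\lambda\to0$.

Proposition \ref{p:patch} gives the first identity in (\ref{eq:fd}), with self-adjoint terms after taking real parts. We replace $r$ by $-\gamma(\Ss^{-1}r)^\circ$. This changes $r$ by a gradient, makes it odd at $0$, and gives $|r_1|_u\le\|r\|_u\le\varepsilon$. We normalise $\omega_0(\Phi_1)=0$. The integral in (\ref{eq:gk}) equals
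\[
\ip{v^\lambda}\cur=\ip\cur{f_1}-\lambda\ip{v^\lambda}{f_1}+\ip{v^\lambda}{r_1}.
\]
As $\varepsilon$ is arbitrary, the limit exists, and $|\sigma-\ip\cur{f_1}|\le C\varepsilon\chi^{1/2}$. So $\sigma$ is a uniform limit of real polynomials. By (\ref{eq:energy}), $0\le\sigma\le C\chi$.

The functional $\mathfrak m(g)=\sum_xx\,\omega_u((n_x-u)g)$ vanishes on $\fO$. It satisfies $\mathfrak m(\Ll f)=-\ip\cur f$ and $\mathfrak m(\nabla g)=\chi\,\partial_u\omega_u(g)$. Applying it to (\ref{eq:fd}) we get $\chi\,\partial_u\omega_u(\Phi_1)=\ip\cur{f_1}$. Since $\chi^{-1/2}$ is integrable, $|\omega_u(\Phi_1)-\Phi(u)|\le C\varepsilon$. Next,
\[
2\gamma\|f_1^o\|_u^2\le\gamma|f_1^\circ|_u^2=\ip{f_1}{\cur-r_1},
\]
where $f_1^o$ is the off-diagonal part. Hence $\|f_1^o\|_u\le C$ and $|\gamma|f_1^\circ|_u^2-\sigma|\le C\varepsilon$.

The second identity is the first one for the interaction $-h_I$, whose current is $-\cur$. Its Green--Kubo limit is the same, because (\ref{eq:fd}) gives $\ip\cur{f_1}=\ip{f_2}{\Ll f_1}+O(\varepsilon)=-\ip{f_2}\cur+O(\varepsilon)$.

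Finally, Lemma \ref{l:hop} gives $\nabla n_0=\Ll k-r_0$ with fixed $k,r_0\in\fO$. Then
\[
\chi=\mathfrak m(\nabla n_0)=-\ip\cur k=-\ip{f_2}{r_0}+O(\varepsilon)\le C\sqrt{\chi(\sigma+C\varepsilon)}+O(\varepsilon),
\]
so that $\sigma\ge c\chi$.\qed

\section{Fluctuation formula}\label{s:formula}

From now on a prime on a function of $x$ denotes $\partial_x$.

\begin{definition}
A \emph{cycle} is a pair $(u,j)$ of smooth functions of $(t,x)\in\mathbb R\times[0,1]$, with a common period in $t$, such that
\[
0<u<1,\qquad u(t,0)=u_L,\qquad u(t,1)=u_R,\qquad\partial_tu+j'=0 .
\]
We write $\Av$ for the average over $[0,1]$ and over one period.
\end{definition}

The time average $q$ of $j(t,x)$ does not depend on $x$. For every continuous function $k$, an integration by parts in $x$ gives
\begin{equation}\label{eq:null}
\Av\big[(j-q)\,k(u)\,u'\big]=0 .
\end{equation}
In particular $\Av[j\,\Phi(u)'/\sigma(u)]=-q\Delta$. Hence the following two suprema over all cycles coincide:
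\begin{align}
\Theta(s)&=\sup\Av\Big[sj-\frac{(j+\Phi(u)')^2}{4\sigma(u)}\Big]\label{eq:Theta}\\
&=\sup\Av\Big[\Big(s+\frac\Delta2\Big)j-\frac{j^2+(\Phi(u)')^2}{4\sigma(u)}\Big].\label{eq:Theta2}
\end{align}
The function $\Theta$ is convex and finite. So is $U(q)=\sup_s(sq-\Theta(s))$, as time independent cycles show.

\begin{theorem}\label{th:main}
Assume {\rm({\bf H1})} and {\rm({\bf H2})}. For all $\gamma,\gamma_0>0$, $0<u_R\le u_L<1$ and $s,q\in\mathbb R$,
\[
\lim_{N\to\infty}N\theta_N(s)=\Theta(s),\qquad\lim_{N\to\infty}NU_N(q/N)=U(q).
\]
\end{theorem}

The first limit is proved in Sections \ref{s:micro} and \ref{s:proof}. It implies the second, because pointwise convergence of finite convex functions implies that of their conjugates when the conjugate of the limit is finite.

We now evaluate $U$. Put $\sigma_*=\max_{[0,1]}\sigma$ and
\[
\bar q=\int_{u_R}^{u_L}D(u)\,du,\qquad q_*=\int_{u_R}^{u_L}\frac{D(u)\,du}{\sqrt{1-\sigma(u)/\sigma_*}} .
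\]
If $u_L>u_R$, then $\bar q<q_*\le\infty$. The formula below is a form of the one found by Bodineau and Derrida \cite{BD} under the hypothesis that optimal profiles do not depend on time. In \cite{BDGJL06} this hypothesis is verified under a concavity condition on $\sigma$ and $D$. We need no such condition.

\begin{theorem}\label{th:add}
Let $u_L>u_R$. For $|q|\le q_*$,
\begin{equation}\label{eq:BD}
U(q)=\max_{\lambda\ge-q^2/(4\sigma_*)}\bigg\{\int_{u_R}^{u_L}\frac{\sqrt{q^2+4\lambda\sigma(u)}-q}{2\chi(u)}\,du-\lambda\bigg\}.
\end{equation}
The right side is a lower bound on $U(q)$ for every $q$. It equals $U(q)$ for every $q$ if $\sigma_*$ is attained in $[u_R,u_L]$.
\end{theorem}

Since $\sigma(0)=\sigma(1)=0$, the last condition holds whenever $u_R$ and $1-u_L$ are small enough.

\medskip
\pf Consider a cycle with mean current $q$, and $\lambda\ge-q^2/(4\sigma_*)$. Let $v=\Phi(u)$, $w=\sqrt{q^2+4\lambda\sigma}$ and $k=q(1-\sigma/\sigma_*)/w$, with $k=0$ where $w=0$. Then $|k|\le\sqrt{1-\sigma/\sigma_*}$, and $k$ is a continuous function of $u$. Direct expansion gives
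\[
\frac{j^2+v'^2}{4\sigma}=\frac{(j-q)^2+2k(j-q)(v'+w)+(v'+w)^2}{4\sigma}
+(j-q)\Big(\frac q{2\sigma_*}-\frac{kv'}{2\sigma}\Big)-\frac{wv'}{2\sigma}-\lambda .
\]
The first term is non negative. The second has zero average by (\ref{eq:null}). The third has average $\int_{u_R}^{u_L}w/(2\chi)\,du$. So $\Av[(j+v')^2/(4\sigma)]\ge U_0(q)$, where $U_0$ is the right side of (\ref{eq:BD}). Writing $\lambda=\lambda_1-q^2/(4\sigma_*)$ with $\lambda_1\ge0$ exhibits $U_0$ as a supremum of convex functions of $q$. Therefore $U\ge U_0$.

If $|q|\le q_*$, choose $\lambda$ with $\int_{u_R}^{u_L}D/w\,du=1$. The relation $x=\int_u^{u_L}D/w$ defines a Lipschitz profile with $v'=-w$. With $j=q$ it gives equality, and it can be approximated in $H^1$ by smooth profiles. If $|q|>q_*$ and $\sigma(u_*)=\sigma_*$ with $u_*\in[u_R,u_L]$, take $\lambda=-q^2/(4\sigma_*)$ and insert a constant piece of length $1-q_*/|q|$ at height $u_*$.\qed

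\begin{corollary}
The Gallavotti--Cohen symmetry $\Theta(s)=\Theta(-s-\Delta)$ holds, even if the Hamiltonian is not invariant under time reversal. Moreover $N\mathbf{ep}_N\to\bar q\Delta$.
\end{corollary}

\pf Reverse the time of a cycle in (\ref{eq:Theta2}). For the second claim we may assume $u_L>u_R$. Taking $\lambda$ near $0$ shows that $U_0(q)>0$ for $q\ne\bar q$. So $\Theta'(0)=\bar q$, and convexity gives $N\theta_N'(0)\to\bar q$.\qed

\section{Estimates on the principal eigenvalue}\label{s:micro}

Fix $s$. From now on $\Aa$ and $\Ss$ refer to the sites $0,\dots,N$, and $\|\cdot\|$ is the operator norm. We write $\re g=(g+g^*)/2$, and $\ex\cdot$ for the expectation in the state under consideration.

Expand an operator $F$ in products of Pauli matrices. Let $\deg F$ be the largest number of sites in a product that occurs. Let $\|F\|_{\rm tot}$ be the sum of the moduli of the coefficients. Let $\|F\|_{\rm loc}$ be the maximum over $x$ of this sum restricted to products acting on $x$. Then
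\begin{equation}\label{eq:comm}
\|[F,g]\|_{\rm tot}\le2\deg g\,\|F\|_{\rm loc}\|g\|_{\rm tot},\qquad\|Q_xF\|\le\|F\|_{\rm loc}.
\end{equation}

Let $\mathcal K=\{u\in L^2(0,1):0\le u\le1\}$, with the weak topology, in which it is compact. Put $e_k(x)=\sqrt2\sin k\pi x$ and $X_k(u)=\int e_ku$. A \emph{polynomial} is a real polynomial $G$ in finitely many $X_k$. A \emph{field} is a finite sum $E(x;u)=\sum_i\varphi_i(x)G_i(u)$, with $\varphi_i$ smooth and real and $G_i$ polynomials. An example is $\mathsf DG=\sum_k(\partial G/\partial X_k)\,e_k'$.

Substituting $N^{-1}\sum_xe_k(x/N)n_x$ for $X_k$ defines diagonal operators $\hat G$ and $\hat E_x=\widehat{E(x/N;\cdot)}$. They do not act on the sites $0$ and $N$. They have bounded degree, $\|\cdot\|_{\rm tot}=O(1)$ and $\|\cdot\|_{\rm loc}=O(N^{-1})$. An exchange along a bond changes them by $O(N^{-2})$.

\begin{definition}
A \emph{control of order $m$} is a family $\alpha=(G,F,(g_x)_{0\le x\le N},W_L,W_R)$ as follows. The polynomial $G$ depends on $X_1,\dots,X_m$, with degree and moduli of coefficients at most $m$. The other entries are self-adjoint operators, with $g_x$ odd at $x$, $W_L$ not acting on $0$, $W_R$ not acting on $N$, and
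\[
\deg F,\quad \|F\|_{\rm tot},\quad N\|F\|_{\rm loc},\quad N\|g_x\|,\quad \|W_L\|,\quad\|W_R\|\ \le\ m .
\]
A sequence of controls $\alpha_N$ is \emph{admissible} if their order is bounded.
\end{definition}

Let $\ell_\pm$ be the affine functions with $\ell_\pm(0)=-s\mp\mu_L/2$ and $\ell_\pm(1)=\mp\mu_R/2$, so that $\ell_\pm'=s\pm\Delta/2$. Put
\begin{gather*}
Y_\pm=N\hat G+\sum_x\ell_\pm(x/N)n_x,\qquad\Gamma(F)=\gamma\sum_x(Q_xF)^2,\\
\mathcal B=(n_0-u_L)W_L+(n_N-u_R)W_R,
\end{gather*}
and define the self-adjoint operators
\begin{align*}
\Vv_+(\alpha)&=\Aa(Y_++F)+\Gamma(F)+\gamma\sum_x(g_x^2-g_x)+N^{-1}\mathcal B,\\
\Vv_-(\alpha)&=-\Aa(Y_-+F)-2\Ss F-\Gamma(F)+3\gamma\sum_x(g_x^2-g_x)+N^{-1}\mathcal B .
\end{align*}
The next lemma bounds the eigenvalue from both sides.

\begin{lemma}\label{l:eig}
Let $\Psi$ be as in Proposition \ref{p:perron}, and let
\[
\Xi=e^{-F/2}e^{-Y_\pm/2}\,\Psi\,e^{-Y_\pm/2}e^{-F/2}.
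\]
In the state $\Xi^{\pm2}/\tr\Xi^{\pm2}$ we have $\pm\theta_N(s)\le\ex{\Vv_\pm(\alpha)}+C_mN^{-2}$, for every control $\alpha$ of order $m$.
\end{lemma}

\pf Write the state as $\xi^2$ with $\xi>0$. Put $Y=Y_\pm$, $B=e^{F/2}e^{Y/2}$ and $\tilde L=BLB^{-1}$. Let $L_\ell$ now denote the operators of $\Ll_{N,s}$. The eigenvalue equation becomes $\tilde K^*\Xi+\Xi\tilde K+\sum_\ell\tilde L_\ell^*\Xi\tilde L_\ell=\theta_N\Xi$. Multiplying by $\Xi^{\pm2-1}$ and taking the trace we obtain
\begin{gather*}
\theta_N=\langle\tilde K+\tilde K^*\rangle+\sum_\ell T_\pm(\tilde L_\ell),\\
T_+(L)=\tr\xi L^*\xi L,\qquad T_-(L)=\tr\xi^3L^*\xi^{-1}L .
\end{gather*}
Expanding the squared Hilbert--Schmidt norm of $\xi^{-1/2}L\xi^{3/2}-\xi^{1/2}L'\xi^{1/2}$ gives, for any operator $L'$,
\begin{equation}\label{eq:inv}
T_-(L)\ge2\,\re\ex{L^*L'}-T_+(L').
\end{equation}
We treat the three parts of the generator in turn. Since $\|F\|\le m$, (\ref{eq:comm}) bounds the Taylor remainders of conjugation by $e^{F/2}$, each commutator with $F$ gaining a factor $N^{-1}$.

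{\it Hamiltonian.} Each $h_I$ is a combination of matrix units $e$ on $I$ that preserve the particle number. For these, $[Y,e]=y\,e$, where $y$ is a polynomial in the $\hat X_k$ with coefficients $O(N^{-1})$. Hence $e^{Y/2}e\,e^{-Y/2}=e^{y/2}e$, and
\[
\tilde h_I=h_I+\tfrac12[Y+F,h_I]+(\text{double commutators})+O(N^{-3}).
\]
The double commutators are self-adjoint. So the Hamiltonian contributes $\ex{\Aa(Y+F)}+O(N^{-2})$.

{\it Dephasing.} Fix $x$. Put $Z=Z_x$, $\varphi=Q_xF$, $g=g_x$ and $\xi'=Z\xi Z$. Let $\delta$ be the Hilbert--Schmidt norm of $\xi-\xi'$, so that $\tr\xi\xi'=1-\delta^2/2$. For every self-adjoint $y$ odd at $x$,
\begin{equation}\label{eq:odd}
|\ex y|\le\delta\ex{y^2}^{1/2},\qquad\tr y(\xi\xi'+\xi'\xi)=0,\qquad\tr\xi'y\xi y\le\ex{y^2}.
\end{equation}
The first follows from $2\ex y=\tr y\big(\xi(\xi-\xi')+(\xi-\xi')\xi'\big)$, the second from parity, and the third from the Schwarz inequality.

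The contribution of $x$ is $\frac\gamma2(T_\pm(\tilde Z)-1)$, where
\[
\tilde Z=\big(1+\varphi+\tfrac12\varphi^2+\tfrac14[F,\varphi]\big)Z+O(N^{-3}).
\]
The operator $[F,\varphi]$ is anti-self-adjoint and $O(N^{-2})$. By (\ref{eq:odd}),
\begin{align*}
T_+(\tilde Z)-1&\le-\delta^2/2+2\ex{\varphi^2}+O(\delta N^{-2}+N^{-3})\\
&\le2\ex{\varphi^2+g^2-g}+O(N^{-3}).
\end{align*}
For the other sign use (\ref{eq:inv}) with $L'=(1+y)Z$ and $y=\varphi-2g$. Together with (\ref{eq:odd}) and $\delta^2/2\ge2\ex{g-g^2}$, it gives
\begin{align*}
T_-(\tilde Z)-1&\ge\delta^2/2-2\ex{\varphi+y}+\ex{2\varphi^2-(\varphi-y)^2}-O(N^{-3})\\
&\ge2\ex{-2\varphi+\varphi^2+3g-3g^2}-O(N^{-3}).
\end{align*}

{\it Reservoirs.} Consider the left one; the right one is treated in the same way. Write $a,n,u$ for $a_0,n_0,u_L$. The map
\[
\mathcal M(g)=\gamma_0\sqrt{\chi(u)}\,(aga^*+a^*ga)-\tfrac12\gamma_0\big\{u(1-n)+(1-u)n,\,g\big\}
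\]
is self-adjoint for the Hilbert--Schmidt product. Put
\[
\beta=\tr\xi\,e^{-F/2}\mathcal M(e^{F/2}\xi e^{F/2})e^{-F/2}.
\]
The term of first order in $F$ is the form of the commutator of $\mathcal M$ with the self-adjoint map $\frac12\{F,\cdot\}$. It is both real and imaginary, so it vanishes. Hence $\beta=\tr\xi\mathcal M(\xi)+O(N^{-2})$.

Let $\xi_0,\xi_1$ be the diagonal blocks of $\xi$ for $n=0,1$. For $w>0$ not acting on the site $0$,
\[
2\,\tr\xi a\xi a^*=2\,\tr\xi_0\xi_1\le\tr\xi_0^2w+\tr\xi_1^2w^{-1}\le\ex{(1-n)w+nw^{-1}}.
\]
Take $w=\exp(\mu_L/2-W/(\gamma_0N))$, with $W$ self-adjoint of norm $O(1)$. We get
\begin{equation}\label{eq:bdry}
\beta\le N^{-1}\ex{(n-u)W}+O(N^{-2}).
\end{equation}

After conjugation by $e^{Y/2}$ the two rates are $\gamma_0ue^{\mp\mu_L/2}$ and $\gamma_0(1-u)e^{\pm\mu_L/2}$. For the upper sign both equal $\gamma_0\sqrt{\chi(u)}$. The contribution of the reservoir is then $\beta$, and we take $W=W_L$.

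For the lower sign apply (\ref{eq:inv}), with $L'$ the positive multiple of $\tilde L$ whose rate is $\gamma_0\sqrt{\chi(u)}$. The geometric mean of the rates of $\tilde L$ and $L'$ is the original rate in (\ref{eq:gen}). Let $\Ll_L$ be the part of $\Ll_N$ due to the left reservoir. The contribution is at least
\[
2\big\langle e^{-F/2}\Ll_L(e^F)e^{-F/2}\big\rangle-\beta=2\ex{\Ll_L(F)}-\beta+O(N^{-2}).
\]
Now $\Ll_L(F)=N^{-1}(n-u)W'-\frac12\gamma_0Q_0F$, with $\|W'\|=O(1)$. The first term is absorbed by taking $W=W_L+2W'$ in (\ref{eq:bdry}). The second is absorbed by using $g_0+\gamma_0Q_0F/(3\gamma)$ in the dephasing estimate at $0$, at a cost $O(N^{-2})$. Adding all contributions proves the lemma.\qed

\begin{definition}
A sequence of states, indexed by infinitely many $N$, is \emph{weakly driven with constant $\kappa$} if, for every admissible sequence of controls,
\[
\limsup_N\Big\langle N\Big(\Aa F+\sum_xg_x\Big)+\mathcal B-\kappa N\sum_x\big((Q_xF)^2+g_x^2\big)\Big\rangle\le\kappa .
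\]
\end{definition}

Multiplying a control by real constants, we see that $\ex{\mathcal B}\to0$ and
\begin{equation}\label{eq:wd}
\limsup_N N\Big|\Big\langle\Aa F+\sum_xg_x\Big\rangle\Big|\le2\kappa\limsup_N\Big(N\sum_x\ex{(Q_xF)^2+g_x^2}\Big)^{1/2}.
\end{equation}
A state defines a law on configurations, and therefore on step functions in $\mathcal K$. We always pass to a subsequence along which these laws converge, and call the limit $\mathbb P$. Let $\mathcal K_1$ be the set of $u\in\mathcal K\cap H^1$ with $u(0)=u_L$ and $u(1)=u_R$.

\begin{lemma}\label{l:le}
For a weakly driven sequence, $\mathbb P(\mathcal K_1)=1$ and $\int\|u'\|_{L^2}^2\,d\mathbb P\le C\kappa^2$. For every $f\in\fA$ and every field $E$,
\begin{equation}\label{eq:le}
\frac1N\sum_x\big\langle\hat E_x\tau^xf\big\rangle\to\iint E(x;u)\,\omega_{u(x)}(f)\,dx\,d\mathbb P ,
\end{equation}
the sum being over the translates contained in the chain. If $G$ is a polynomial and $\tau^xf$ stays at a fixed distance from the left end, then $\langle\hat G\tau^xf\rangle\to\omega_{u_L}(f)\int G\,d\mathbb P$. The same holds at the right end with $u_R$.
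\end{lemma}

\pf For $f\in\fO$ both limits are zero by (\ref{eq:wd}). So let $f=n_A=\prod_{x\in A}n_x$, with $|A|=k$.

Consider a real combination $\sum c_{B,b}(n_B-n_{B^b})\hat G$, where $|B|\le k$ and $B^b$ is $B$ with a point moved along $b$. Let $c_z$ be the sum of $|c_{B,b}|$ over the terms with $z\in B\cup b$, and suppose that the $c_z$ are bounded. We claim that
\begin{equation}\label{eq:move}
\limsup_N\Big|\sum c_{B,b}\big\langle(n_B-n_{B^b})\hat G\big\rangle\Big|\le C_{k,G}\,\kappa\limsup_N\Big(\frac1N\sum_zc_z^2\Big)^{1/2}.
\end{equation}
Indeed, each $(n_B-n_{B^b})\hat G$ differs by $O(N^{-2})$ from its image $\psi$ under $p_b$. By Lemma \ref{l:hop}, $\psi=\Aa(k_b\psi)-r(\psi)$, and $\|r(\psi)\|\le C_{k,G}$ by (\ref{eq:comm}). Take $F=N^{-1}\sum c_{B,b}k_b\psi$, and split $-N^{-1}\sum c_{B,b}r(\psi)$ into operators $g_x$ odd at $x$. These controls are admissible, and (\ref{eq:wd}) gives (\ref{eq:move}).

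Near the left end, move one point of $A+x$ to the site $0$. This takes boundedly many steps, so the right side of (\ref{eq:move}) vanishes. Since $\ex{\mathcal B}\to0$, we may then replace $n_0$ by $u_L$. Repeating this $k$ times proves the boundary statement.

For (\ref{eq:le}) fix $\varepsilon>0$. Move the $i$-th point of $A+x$ to the right by a distance uniformly distributed in $((i-1)\varepsilon N,i\varepsilon N]$, starting from the last point so that no collision occurs. The $O(\varepsilon N)$ values of $x$ for which there is no room are discarded. After averaging over $x$ we have $c_z=O(\varepsilon)$. So, with an error $O(\varepsilon)$, the operator $\tau^xf$ is replaced by the product of the mean densities in $k$ consecutive windows of length $\varepsilon$. This is a continuous function on $\mathcal K$. Let $N\to\infty$ and then $\varepsilon\to0$, using Lebesgue's differentiation theorem.

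Finally, apply the construction of $F$ and $g_x$ to $\sum_x(n_{x+1}-n_x)\hat E_x$. We have $\|\Aa\hat E_x\|=O(N^{-1})$. Hence $NQ_xF$ and $Ng_x$ are, up to $O(N^{-1})$, products of $\hat E_x$ with local operators whose norms are bounded independently of $E$. Summation by parts and (\ref{eq:wd}) give
\[
\bigg|\int\Big(u_RE(1)-u_LE(0)-\int_0^1E'u\,dx\Big)d\mathbb P\bigg|\le C\kappa\|E\|_{L^2(dx\,d\mathbb P)} .
\]
Fields are dense in $L^2(dx\,d\mathbb P)$, so the first assertion follows from Riesz's theorem.\qed

For fields $E_1,E_2$ and $u\in\mathcal K_1$ define
\begin{align*}
\Hh_+(u)&=\int_0^1\Big((E_2-E_1)\Phi(u)'+\sigma(u)\big(2E_1^2+2E_2^2\big)\Big)dx,\\
\Hh_-(u)&=\int_0^1\Big((E_2-E_1)\Phi(u)'+\sigma(u)\big(\tfrac23E_1^2-2E_2^2\big)\Big)dx .
\end{align*}

\begin{lemma}\label{l:choice}
Fix a sign and $\varepsilon>0$. Suppose that $E_1+E_2=\ell_\pm'+\mathsf DG$, and that $|E_i|,|E_i'|\le M$ on $[0,1]\times\mathcal K$. Then there is an admissible sequence $\alpha_N^0=(G,F^0,g^0,0,0)$ with the following properties.
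\begin{itemize}
\item[(a)] The upper limit of $N\big(\|\Vv_\pm(\alpha^0_N)\|+\|\Gamma(F^0)\|+\sum_x\|g_x^0\|^2\big)$ is bounded by a constant depending only on $M$ and $\varepsilon$.
\item[(b)] For every weakly driven sequence,
\[
\limsup_N\Big|N\ex{\Vv_\pm(\alpha_N^0)}\mp\int\Hh_\pm\,d\mathbb P\Big|\le\varepsilon .
\]
\end{itemize}
\end{lemma}

\pf Take the decompositions (\ref{eq:fd}) with accuracy $\varepsilon_1\le1$. Put
\[
F_i=N^{-1}\sum_x\re(\hat E_{i,x}\tau^xf_i),\qquad F^0=F_1+F_2 .
\]
Such sums omit a fixed number of sites at each end, so that (\ref{eq:fd}) holds in the finite chain for all translates used.

Call an operator \emph{negligible} if it equals $\sum_xy_x+O(N^{-2})$, with $y_x$ odd at $x$ and $\|y_x\|=O(N^{-2})$, except for boundedly many $x$ where $\|y_x\|=O(N^{-1})$. For $\min I=x$, Taylor's formula gives
\[
\mi[h_I,Y_\pm]=N^{-1}(\hat E_{1,x}+\hat E_{2,x})\,\mi\Big[h_I,\sum_zzn_z\Big]+O(N^{-2}).
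\]
All terms here are annihilated by $\prod_{z\in I}(1-Q_z)$. Hence $\Aa Y_\pm$ differs from $N^{-1}\sum_{x,i}\re(\hat E_{i,x}\tau^x\cur)$ by a negligible operator. The operator $N^{-1}\sum_x(\Aa\hat E_{i,x})\tau^xf_i$ is also negligible. Indeed $[h_I,\hat E_{i,x}]\tau^xf_i$ is $O(N^{-2})$, and it is annihilated by the same projection unless $I$ meets the support of $\tau^xf_i$.

Put $c_+=\gamma$, $F_+=F_1-F_2$, $c_-=3\gamma$ and $F_-=F_1/3+F_2$. With $g_x=Q_xF_\pm$ the definitions give
\begin{align*}
\Vv_+&=\Aa Y_++(\Aa+\Ss)F_1+(\Aa-\Ss)F_2+2\Gamma(F_1)+2\Gamma(F_2),\\
-\Vv_-&=\Aa Y_-+(\Aa+\Ss)F_1+(\Aa-\Ss)F_2+\tfrac23\Gamma(F_1)-2\Gamma(F_2).
\end{align*}
By (\ref{eq:fd}), the first three terms of either line add up to
\begin{equation}\label{eq:lin}
N^{-1}\sum_x\re\big(\hat E_{2,x}\tau^x\nabla\Phi_2-\hat E_{1,x}\tau^x\nabla\Phi_1\big)+\sum_xy_x+O(N^{-2}).
\end{equation}
Here $y_x$ is $N^{-1}\sum_i\re(\hat E_{i,x}\tau^xr_i)$ plus the term of index $x$ of a negligible operator. We choose $g^0_x=Q_xF_\pm\pm y_x/c_\pm$. This cancels $\sum_xy_x$, at the price of adding $\sum_x\big(y_x^2/c_\pm\pm\{y_x,Q_xF_\pm\}\big)$ to $\Vv_\pm$.

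Sum by parts in (\ref{eq:lin}). Away from the ends, use $Q_xF_i=N^{-1}\hat E_{i,x}\tau^xf_i^\circ+O(N^{-2})$. Up to $o(1)$ in norm, $N\Vv_\pm(\alpha_N^0)$ becomes a finite sum of the bulk and boundary expressions of Lemma \ref{l:le}. Their fields are bounded in terms of $M$, and their local operators depend only on $\varepsilon_1$. This proves (a).

By Lemma \ref{l:le} and Theorem \ref{th:fd}, $\limsup N\sum_x\ex{y_x^2}\le C_M\varepsilon_1^2$ and $\limsup N\ex{\Gamma(F_\pm)}\le C_M$. So the added terms contribute at most $C_M\varepsilon_1$. The others converge to $\pm\int\Hh_\pm\,d\mathbb P$ with an error at most $C_M\varepsilon_1$, after integrating by parts back in $x$. Choosing $\varepsilon_1$ in terms of $M$ and $\varepsilon$ proves (b).\qed

The states in Lemma \ref{l:eig} are not known to be weakly driven. The minimax theorem removes this difficulty.

\begin{lemma}\label{l:minimax}
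Let $\alpha_N^0$ be given by Lemma \ref{l:choice} and let $V$ be a polynomial. According to the sign, put
\[
\mathcal U_N(\alpha)=N\Vv_+(\alpha)-\hat V\quad\text{or}\quad\mathcal U_N(\alpha)=N\Vv_-(\alpha)+2N\Gamma(F-F^0)-\hat V .
\]
Consider either all controls, or only those with the same $G$ as $\alpha^0_N$. Let $\lambda\in\mathbb R$. Suppose that for every $m$ there are infinitely many $N$ such that the largest eigenvalue of $\mathcal U_N(\alpha)$ is at least $\lambda$ for all these controls of order $m$.

Then there is a weakly driven sequence of states such that $\liminf\ex{\mathcal U_N(\alpha_N)}\ge\lambda$ for all admissible sequences of these controls. Its constant depends only on $\varepsilon$, $M$ and upper bounds for $|\lambda|$ and $\sup_{\mathcal K}|V|$.
\end{lemma}

\pf Controls of order $m$ form a compact convex set. The function $\tr\rho\,\mathcal U_N(\alpha)$ is linear in $\rho$ and convex in $\alpha$. By the minimax theorem, a single state satisfies $\ex{\mathcal U_N(\alpha)}\ge\lambda$ for all $\alpha$ of order $m$. A diagonal choice, with $m\to\infty$, gives the sequence.

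Let $\alpha=(0,F,g,W_L,W_R)$ be admissible. Use Lemma \ref{l:choice}(a) and $\pm\{y,z\}\le y^2+z^2$. For large $N$,
\[
\mathcal U_N(\alpha_N^0+\alpha)\le C+N\Big(\pm\Aa F-(1\mp1)\Ss F-c_\pm\sum_xg_x\Big)+\mathcal B+CN\sum_x\big((Q_xF)^2+g_x^2\big).
\]
The expectation of the left side has lower limit at least $\lambda$. Since $\Ss F=-\gamma\sum_xQ_xF$, an invertible linear change of $(F,g,W_L,W_R)$ turns this into the definition of a weakly driven sequence.\qed

\section{Proof of the fluctuation formula}\label{s:proof}

\subsection{Upper bound}

Let $\lambda<\limsup N\theta_N(s)$ and $b=s+\Delta/2$. By Lemma \ref{l:eig}, Lemma \ref{l:minimax} applies with the upper sign, all controls and $V=0$. We may take $\alpha_N^0$ for $G=0$, $E_1=b$, $E_2=0$. We obtain a law $\mathbb P$ on $\mathcal K_1$. By Lemma \ref{l:choice}(b), $\lambda\le\int\Hh_+\,d\mathbb P$ whenever $E_1+E_2=b+\mathsf DG$. With $e=E_2-E_1$, this means that
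\[
\lambda\le\iint\big(\sigma(u)(b+\mathsf DG)^2+e\,\Phi(u)'+\sigma(u)e^2\big)dx\,d\mathbb P
\]
for all polynomials $G$ and fields $e$.

Let $e$ approach $-\Phi(u)'/(2\sigma(u)+\delta)$ in $L^2(dx\,d\mathbb P)$, and let $\delta\to0$. The last two terms give $-\int\mathcal I\,d\mathbb P$, where
\[
\mathcal I(u)=\int_0^1\frac{(\Phi(u)')^2}{4\sigma(u)}\,dx
\]
with the convention $0/0=0$. In particular $\mathcal I$ is integrable.

Let $E$ be the element of least norm in the closure of the affine space $\{b+\mathsf DG\}$ in $L^2(\sigma(u)\,dx\,d\mathbb P)$, and put $j=2\sigma(u)E$. Orthogonality gives $\iint j\,\mathsf DG=0$ for all $G$, and $\iint\sigma E^2=b\iint\sigma E$. Hence
\begin{equation}\label{eq:closed}
\lambda\le\iint\Big(bj-\frac{j^2+(\Phi(u)')^2}{4\sigma(u)}\Big)dx\,d\mathbb P .
\end{equation}

We use the superposition principle \cite[Theorem 7.1]{AT} in the following form. Let $\mathbb P$ be a probability on $\mathbb R^{\mathbb N}$ and let $c_k\in L^1(\mathbb P)$. Suppose that $\int\sum_kc_k\partial_kG\,d\mathbb P=0$ for all bounded $C^1$ cylinder functions $G$ with bounded derivatives. Then, for every $T$, there is a random path on $[0,T]$ with law $\mathbb P$ at each time, whose coordinates are absolutely continuous and solve $\dot X_k=c_k(X)$.

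We embed $\mathcal K$ in $\mathbb R^{\mathbb N}$ by the $X_k$ and take $c_k=\int e_k'j\,dx$. Polynomials suffice as test functions because $\mathcal K$ is compact. We obtain a random path $u_t$ which, with $j_t=j(\cdot\,;u_t)$, solves the continuity equation weakly.

We close this path. Let $u^{\rm lin}$ be the affine element of $\mathcal K_1$. Join $u_T$ to it by $(1-t^2)u_T+t^2u^{\rm lin}$, $0\le t\le1$, with the current that vanishes at $x=0$. This current is $O(t)$, while the mobility is at least $ct^2$. Moreover $(u,z)\mapsto z^2/\chi(u)$ is convex. So the integrand of (\ref{eq:Theta2}) has integral at least $-C(1+\mathcal I(u_T))$ along this piece. Join $u^{\rm lin}$ to $u_0$ by the reversed construction. Taking expectations and using (\ref{eq:closed}), we find one weak solution of period $T+2$ whose integral over a period is at least $\lambda T-C$, with $C$ independent of $T$.

We regularise it in three steps. First, take a convex combination with $(u^{\rm lin},0)$, giving the latter a small weight. The integral converges as the weight vanishes, by the same convexity, the bounds on $D$ and dominated convergence. Now $u$ stays in a compact part of $(0,1)$, where the integral is continuous under $L^2$ convergence of $(u,u',j)$. Second, mollify in time, so that $u$ is smooth in $t$ with values in $H^1$. Third, truncate the sine series of $u-u^{\rm lin}$ and the cosine series of $j$ at the same order. This preserves the continuity equation, and the densities converge uniformly.

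The result is a cycle. Hence $(T+2)\Theta(s)\ge\lambda T-C$, and $\lambda\le\Theta(s)$.

\subsection{Lower bound}

Fix a cycle $(u^*,j^*)$ and $0<\varepsilon<1$. We shall apply Lemma \ref{l:eig} with polynomials $G_t$ that follow the cycle up to a large time $T$.

\medskip
\noindent{\it Step 1: the path.} Let $\bar u\in\mathcal K_1$ be the profile for which $\Phi(\bar u)$ is affine. Keep the cycle for $t\ge1$. On $[0,1]$, let $u^*$ interpolate linearly between $\bar u$ and $u^*(1)$, with a current solving the continuity equation. For $t<0$ put $u^*=\bar u$ and $j^*=-\Phi(\bar u)'$. Write $v^*=\Phi(u^*)$ and $\sigma^*=\sigma(u^*)$.

For $t\ge0$, add to $j^*$ the continuous function of $t$ that maximises the integral over $x$ in (\ref{eq:Theta}). This does not decrease the value of the cycle, and it gives $\int(j^*+v^{*\prime})/(2\sigma^*)\,dx=s$. The functions
\[
E_1^*=\frac{3(j^*+v^{*\prime})}{4\sigma^*},\qquad E_2^*=\frac{v^{*\prime}-j^*}{4\sigma^*}
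\]
then satisfy $\int(E_1^*+E_2^*)\,dx=\ell_-'$.

On $[0,1]$, and periodically on $[1,\infty)$, choose a smooth function $\beta_1(t,x)$ and a finite sine series $\vartheta(t,x)$, smooth in $t$. Choose them so that $\beta_1$ and $\beta_2=\ell_-'+\vartheta'-\beta_1$ are uniformly close to $E_1^*$ and $E_2^*$. For $t<0$ take $\beta_1=\vartheta=0$ and $\beta_2=\ell_-'$.

\medskip
\noindent{\it Step 2: the polynomials.} For $u\in\mathcal K$ put $w=u-u^*(t)$. For an integer $n$, let
\[
w_n=\sum_{k\le n}\Big(1-\frac kn\Big)\Big(\int we_k\Big)e_k
\]
be its Fej\'er mean. Let $\psi$ solve $-\psi''=w_n$ with zero boundary values, and put $\dd=\frac12\int w\psi$. We write $\|\cdot\|_2$ for the norm of $L^2(0,1)$. Then
\[
|\psi''|\le1,\qquad\tfrac12\|\psi'\|_2^2\le\dd\le\|w\|_2^2\le1,\qquad\|\psi'\|_\infty\le2\,\dd^{1/4}.
\]
If $u\in\mathcal K_1$, we also have $\|w-w_n\|_2\le\|w'\|_2/n$.

Let $\phi(t,\dd)$ be a function to be chosen, with partial derivatives $\phi_t$ and $\phi_\dd\ge0$. Put
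\[
G_t=\int\vartheta w-\phi(t,\dd),\qquad y=-\phi_\dd\,\psi',\qquad E_1=\beta_1+y,\qquad E_2=\beta_2 .
\]
Then $E_1+E_2=\ell_-'+\mathsf DG_t$. For $u\in\mathcal K_1$, the continuity equation for $u^*$ and an integration by parts give
\begin{equation}\label{eq:HJ}
\partial_tG_t+\Hh_-=-\phi_t+P_t(u)+\phi_\dd\int w_n\big(\Phi(u)-v^*\big)+\int\big(zy+\tfrac23\sigma(u)y^2\big),
\end{equation}
where $z=\frac43\sigma(u)\beta_1-j^*-v^{*\prime}$ and
\[
P_t(u)=\int\Big(w\,\partial_t\vartheta-\vartheta'j^*+(\beta_2-\beta_1)\Phi(u)'+\sigma(u)\big(\tfrac23\beta_1^2-2\beta_2^2\big)\Big).
\]
With $c=\inf D$, the third term on the right of (\ref{eq:HJ}) is at least $\phi_\dd\,(c\|w\|_2^2-C\|w'\|_2/n)$.

Let $t\ge0$, and put $\sigma_0=\frac12\min\sigma^*$. Where $\sigma(u)\ge\sigma_0$, the last integrand in (\ref{eq:HJ}) is at least $-z^2/\sigma_0$. Elsewhere $|w|$ is bounded below, so that set has measure at most $C\|w\|_2^2$. It contributes at least $-C_1\phi_\dd\,\dd^{1/4}\|w\|_2^2$.

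The functional $P_t(u)-\int z^2/\sigma_0$ is bounded and uniformly continuous in $u$ for $\|\cdot\|_2$, uniformly in $t$; to see this, integrate the term with $\Phi(u)'$ by parts. For $u=u^*$, and with $E_i^*$ in place of $\beta_i$, we have $z=0$ and the value is
\[
\Lambda(t)=\int\Big(\ell_-'j^*-\frac{(j^*+v^{*\prime})^2}{4\sigma^*}-\frac{j^*v^{*\prime}}{2\sigma^*}\Big)dx .
\]
By (\ref{eq:null}), the average of $\Lambda$ over a period is the value of the modified cycle in (\ref{eq:Theta}). If the approximations of Step 1 are good enough, the right side of (\ref{eq:HJ}) is therefore at least
\[
\Lambda(t)-2\varepsilon-\phi_t+\big(c\,\phi_\dd-C_1\phi_\dd\,\dd^{1/4}-C_2\big)\|w\|_2^2-C\phi_\dd\|w'\|_2/n .
\]
The constants $C_1,C_2$ do not depend on $T$, $n$ or $\phi$.

Choose $0<\dd_0<1$ with $C_1\dd_0^{1/4}\le c/2$, and put $M_0=2C_2/c$. Let $\varpi$ be smooth and non decreasing, equal to $0$ on $[0,\dd_0/2]$ and to $C_1$ on $[\dd_0,\infty)$. On $[0,T]$ let $\phi$ solve
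\[
\phi_t+\varpi(\dd)\,\phi_\dd=0,\qquad\phi(T,\dd)=M_0\dd .
\]
Since $\varpi$ is non decreasing, $\phi_\dd\ge M_0$. Moreover $\phi=M_0\dd$ for $\dd\le\dd_0/2$. It follows that
\[
-\phi_t+\big(c\,\phi_\dd-C_1\phi_\dd\,\dd^{1/4}-C_2\big)\|w\|_2^2\ge0 .
\]

For $t<0$ we have $z=0$, and $P_t$ is bounded below by a constant, which we call $\Lambda(t)$. Put $\phi(t,\dd)=\phi(0,e^{ct}\dd)$. Then $\phi_t=c\,\dd\,\phi_\dd\le c\,\phi_\dd\|w\|_2^2$. Choose $t_0$ with $e^{-ct_0}=\dd_0/2$, so that $0\le\phi(-t_0,\cdot)\le M_0$.

Finally, on each of the three time intervals, replace $\phi$ by a polynomial close to it in the $C^1$ norm. The resulting $G_t$ are polynomials, with coefficients piecewise smooth in $t$. They have three properties.
\begin{itemize}
\item[(i)] On $[-t_0,T]\times\mathcal K_1$,
\[
\partial_tG_t+\Hh_-\ge\Lambda(t)-3\varepsilon-C_T(1+\|u'\|_2)/n .
\]
\item[(ii)] The functions $\partial_tG_t$, $E_i$ and $E_i'$ are bounded independently of $n$.
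\item[(iii)] The functions $G_{-t_0}$ and $G_T$, and the jumps of $G_t$ at $t=0,1$, are bounded independently of $n$ and $T$.
\end{itemize}

\noindent{\it Step 3: back to the chain.} Fix $t$. Take $\alpha_N^0$ from Lemma \ref{l:choice}, with the lower sign and $G=G_t$. Put $V=\partial_tG_t$ and $\lambda=5\varepsilon-\Lambda(t)$. Suppose that the hypothesis of Lemma \ref{l:minimax} holds for the controls with $G=G_t$. By (ii), the resulting constant $\kappa$ is independent of $n$ and $t$. Lemmas \ref{l:le} and \ref{l:choice}, together with (i), give
\[
\lambda\le\varepsilon-\int(V+\Hh_-)\,d\mathbb P\le4\varepsilon-\Lambda(t)+C_T(1+C\kappa)/n .
\]
We fix $n$ so large that this is impossible. Hence there is an admissible sequence of controls, with $G=G_t$, such that for all large $N$
\[
N\Vv_-(\alpha_N)-\partial_t\hat G_t\le\mathcal U_N(\alpha_N)\le5\varepsilon-\Lambda(t).
\]

Let $t'$ be close to $t$, in the same time interval. Then $N\Aa(\hat G_{t'}-\hat G_t)$ is a sum over $x$ of self-adjoint operators odd at $x$, of norm $O(|t'-t|/N)$. It can be absorbed in the $g_x$, changing $N\Vv_-$ by $O(|t'-t|)$. So the same $F$ serves on a neighbourhood of $t$ independent of $N$, with $6\varepsilon$ in place of $5\varepsilon$. By compactness we may take $F$ piecewise constant on $[-t_0,T]$, with a number of pieces independent of $N$.

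Let $\Xi_t$ be the corresponding operator of Lemma \ref{l:eig}. That lemma gives, in the state $\Xi_t^{-2}/\tr\Xi_t^{-2}$,
\begin{equation}\label{eq:final}
N\theta_N(s)+\big\langle\partial_t\hat G_t\big\rangle\ge\Lambda(t)-6\varepsilon-O(N^{-1}).
\end{equation}
By (\ref{eq:comm}), $\|[F,\partial_t\hat G_t]\|=O(N^{-1})$. Hence, on each piece,
\[
\frac1{2N}\frac d{dt}\log\tr\Xi_t^{-2}=\big\langle\partial_t\hat G_t\big\rangle+O(N^{-1}).
\]
Changing $F$ alters $(2N)^{-1}\log\tr\Xi^{-2}$ by $O(N^{-1})$. Changing $G$ alters it by at most the supremum of the change, plus $O(N^{-1})$. Integrating (\ref{eq:final}) and using (iii), we get
\[
(T+t_0)\liminf_N N\theta_N(s)\ge\int_{-t_0}^T\Lambda(t)\,dt-6\varepsilon(T+t_0)-C,
\]
with $C$ and $t_0$ independent of $T$. Let $T\to\infty$, then $\varepsilon\to0$, and take the supremum over cycles. This completes the proof of Theorem \ref{th:main}.\qed

\section{Examples}

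Both examples concern the Hamiltonian
\[
H=\sum_x\big(J(a_x^*a_{x+1}+a_{x+1}^*a_x)+Vn_xn_{x+1}\big),\qquad J,V\in\mathbb R,\quad J\ne0,
\]
which satisfies ({\bf H1}) and ({\bf H2}). Its current is $\cur=\mi J(a_0^*a_1-a_1^*a_0)$. The hopping term conserves the total current. In $\mathsf h_u$ we thus have
\[
\Ll\cur=-2\gamma\cur+g,\qquad g=JV(n_2-n_{-1})(a_0^*a_1+a_1^*a_0),
\]
with $\|\cur\|_u^2=2J^2\chi$, $\|g\|_u^2=4J^2V^2\chi^2$ and $\ip\cur g=0$.

\subsection{The XX chain}

If $V=0$, then $D=J^2/\gamma$ and $\sigma=D\chi$. These are the coefficients of a symmetric exclusion process. For long chains, the current fluctuations of the quantum model are therefore those of that process, as found in \cite{Z14,CGLP}.

\subsection{The XXZ chain}

If $V\neq0$, we claim that, for $0<u<1$,
\begin{equation}\label{eq:xxz}
\frac{J^2}\gamma\Big(1+\frac{V^2\chi(u)}{2\gamma^2}\Big)^{-1}\le D(u)<\frac{J^2}\gamma .
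\end{equation}
Let $v$ be a weak limit point of $(v^\lambda)^o$ as $\lambda\to0$. Then $\ip v\cur=\sigma$, and $2\gamma\|v\|_u^2\le\sigma$ by (\ref{eq:energy}). Moreover $\ip v{\Ll f}=-\ip\cur f$ whenever $\Ll f$ is off-diagonal in $\mathsf h_u$. Take $f=\cur$ and apply Bessel's inequality:
\[
\frac\sigma{2\gamma}\ge\frac{\sigma^2}{\|\cur\|_u^2}+\frac{(\|\cur\|_u^2-2\gamma\sigma)^2}{\|g\|_u^2}.
\]
This gives (\ref{eq:xxz}) with weak inequalities. Equality on the right would force $v=\cur/(2\gamma)$. But $\Ll g\in\fO$, because $H$ and $g$ are real symmetric matrices. We would get $0=\ip\cur{\Ll g}=-\|g\|_u^2$, which is false.

By (\ref{eq:xxz}), $D$ tends to $J^2/\gamma$ at $u=0,1$ and is smaller in between. So $D$ is not constant, and the interaction survives in the macroscopic functional at every dephasing rate.

\section{Conclusions and outlook}

For long interacting chains with dephasing, the large deviations of entropy production are governed at leading order by one function, the equilibrium Green--Kubo mobility. This holds arbitrarily far from equilibrium. The limit does not depend on the coupling $\gamma_0$ to the reservoirs, and it obeys the Gallavotti--Cohen symmetry.

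Three questions remain open. Outside the range of Theorem \ref{th:add}, we do not know whether a time dependent cycle can do better than all stationary profiles. Our expansions use that the corrector $F$ is bounded, which is special to one dimension. Finally, the constants degenerate as $\gamma\to0$, so the chain without bulk noise is not covered.

\section*{Appendix}

\noindent{\it Proof of Proposition \ref{p:patch}.} On $\fA_0$ consider the seminorm
\[
[g]=\inf\Big\{\sup_u\|r\|_u:\ r\in\fO,\ g-r\in\Ll\fA+\nabla\fA\Big\}.
\]
We must show that $[\cur]=0$. Put $\mathfrak N=\Ll\fA+\nabla\fA_0+\mathbb C\nabla n_0$, and let $0<u<1$. A bounded functional on $(\fO,\|\cdot\|_u)$ that vanishes on $\mathfrak N\cap\fO$ extends by zero on $\mathfrak N$ to $\fA_0=\mathfrak N+\fO$. By Proposition \ref{p:liouville} it vanishes. The Hahn--Banach theorem therefore gives
\[
\cur=\Ll f+\nabla g+c\nabla n_0+r,\qquad g\in\fA_0,\quad r\in\fO,\quad\|r\|_u<\varepsilon .
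\]
For $u=0,1$ this holds with $r=\cur$.

The bound on $r$ persists for nearby densities. By a partition of unity and Weierstrass' theorem, there are finitely many such decompositions, with remainders $r_i$, and real polynomials $\beta_i$ such that
\[
\sum_i\beta_i=1,\qquad\sum_i|\beta_i(u)|\,\|r_i\|_u\le2\varepsilon\quad\text{on }[0,1].
\]
Multiply the $i$-th decomposition by $W=\beta_i\big(l^{-1}\sum_{l<x\le2l}n_x\big)$ and add. To obtain $[\cur]\le2\varepsilon$, it suffices to prove the following four limits as $l\to\infty$, for each $\beta=\beta_i$.

(a) $\sup_u\|(W-\beta(u))r\|_u\to0$. This follows from (\ref{eq:pin}) and the law of large numbers.

(b) $[W\Ll f]\to0$. We have $W\Ll f=\Ll(Wf)-(\Aa W)f$. Only the intervals $I$ crossing an end of $(l,2l]$ contribute to $\Aa W$. Each term $[h_I,W]f$ is $O(l^{-1})$, and its monomials have boundedly many odd sites, at least one of them in $I$. So (\ref{eq:pin}) applies. The same holds for $\tau^{-1}W$.

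(c) $[W\nabla g]\to0$. Modulo a gradient, $W\nabla g$ equals $(\tau^{-1}W-W)g$. Write $g=\Ll f'+r'$ with $r'\in\fO$. Use (b) for the first part. For the second, use (\ref{eq:pin}) and $\|\tau^{-1}W-W\|=O(l^{-1})$.

(d) $[W\nabla n_0]\to0$. Let $\tilde\beta$ be a primitive of $\beta$. For $1\le x\le l$, let $m_x$ be $l^{-1}$ times the number of particles in $[1,l+1]\setminus\{x,x+1\}$. Moving the sites of $[1,l]$ to the right one at a time gives
\[
\nabla\tilde\beta\Big(l^{-1}\sum_{x=1}^ln_x\Big)=\sum_{x=1}^l(n_{x+1}-n_x)\big(\tilde\beta(m_x+l^{-1})-\tilde\beta(m_x)\big).
\]
Hence $W'\nabla n_0$ is a gradient, where $W'=\sum_x\tau^{-x}\big(\tilde\beta(m_x+l^{-1})-\tilde\beta(m_x)\big)$. The function $W'$ is an average of $l$ terms of the form $\tau^{-x}\beta(m_x)+O(l^{-1})$. Each of them is changed by the exchanges along at most four bonds, and then by $O(l^{-1})$. Therefore
\[
|W-W'|_u^2+\sum_b|p_b(W-W')|_u^2\to0
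\]
uniformly in $u$. Neither $W$ nor $W'$ depends on $n_0,n_1$. Lemma \ref{l:hop}, applied to $\psi=(W-W')\nabla n_0$, gives (d).\qed

\end{document}
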